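\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}

\title{Collapse of Waves in Honeycomb Structures}
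\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Honeycomb lattice, Dirac point, nonlinear Dirac equation, self-similar blow-up, Gross--Pitaevskii equation}

\begin{document}

\begin{abstract}
Fefferman and Weinstein derived a cubic Dirac system for the envelope of small wave packets of the nonlinear Schr\"odinger / Gross--Pitaevskii equation (NLS/GP) with a honeycomb lattice potential. They asked whether this system forms singularities, and what the corresponding solutions of NLS/GP do. We prove that (i) for every honeycomb potential with a Dirac point, and for both signs of the nonlinearity, the Dirac system has compactly supported solutions of arbitrarily high regularity which blow up in finite time, in a self-similar way. Under an inequality between the two cubic coefficients, which holds for generic weak potentials, the solutions are $C^\infty$. In that case (ii) the Dirac description of NLS/GP is valid, uniformly in the wave packet parameter $\delta$, until the packet's core has contracted from width $\delta^{-1}$ to a bounded number of lattice cells. The amplitude grows from order $\delta^{1/2}$ to order one, even for the defocusing equation.
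\end{abstract}

\maketitle

\section{Introduction}

The dispersion surfaces of a medium with honeycomb symmetry typically touch in cones, and waves concentrated at the tip of such a cone move like massless relativistic particles. Two settings in which this is observed are:
\begin{enumerate}
\item electrons in graphene \cite{RMP};
\item light in honeycomb photonic lattices \cite{Peleg}, where the medium responds nonlinearly to the intensity.
\end{enumerate}
The standard model for the second setting, and for condensates in optical lattices, is the nonlinear Schr\"odinger / Gross--Pitaevskii equation (NLS/GP)
\begin{equation}\label{nls}
i\D_t\psi=H_V\psi+g|\psi|^2\psi,\qquad H_V=-\Delta+V(\bx),\quad \bx\in\R^2,\quad g\in\R\setminus\{0\}.
\end{equation}

Let $\Lambda_h$ be the lattice generated by $(\sqrt3/2,\pm1/2)$, let $\Omega$ be a period cell, and let $R$ be the clockwise rotation by $2\pi/3$.

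\begin{definition}[\cite{FW12}]
A real-valued $V\in C^\infty(\R^2)$ is a \emph{honeycomb lattice potential} if it is $\Lambda_h$-periodic and, for a suitable choice of origin, $V(-\bx)=V(R^*\bx)=V(\bx)$.
\end{definition}

For $g=0$, Fefferman and Weinstein \cite{FW,FW14} proved that a wave packet of width $\delta^{-1}$, spectrally localized at a conical point, follows the linear Dirac equations for a long time. For $g\ne0$ and amplitude $\delta^{1/2}$ they formally derived a cubic Dirac system. They closed \cite{FW} with two questions: whether this system is globally well-posed or blows up, and how NLS/GP then behaves. Arbunich and Sparber \cite{AS} justified the derivation for $\delta t$ in a fixed interval on which the Dirac solution stays regular.

In this article we show that the Dirac system blows up, and we follow NLS/GP into the collapse. Section \ref{sec:dirac} recalls the Dirac system. In section \ref{sec:blowup} we state the blow-up result, Theorem \ref{thm:blowup}, which covers all honeycomb potentials with a Dirac point. The self-similar profile is constructed in section \ref{sec:profile}. In section \ref{sec:nls} we prove Theorem \ref{thm:nls}. Under the condition $\beta_1>2\beta_2$ on the coefficients \eqref{beta}, it carries the effective Dirac description up to a $\delta$-independent time before the singularity, when the solution has amplitude of order one.

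\section{Dirac points and the nonlinear Dirac equation}\label{sec:dirac}

Let $\bK$ be a vertex of the hexagonal Brillouin zone. Let $L^2_\bK$ be the space of locally square integrable $f$ with $f(\bx+\bv)=e^{i\bK\cdot\bv}f(\bx)$ for $\bv\in\Lambda_h$, with inner product $\langle f_1,f_2\rangle=\int_\Omega\overline{f_1}f_2$. Put $\tau=e^{2\pi i/3}$.

\begin{definition}
We say that $H_V$ has a \emph{Dirac point} at $(\bK,\mu_\star)$ if the null space of $H_V-\mu_\star$ in $L^2_\bK$ has an orthonormal basis $\Phi_1,\Phi_2$ with
\[
\Phi_1(R^*\bx)=\tau\Phi_1(\bx),\qquad \Phi_2(\bx)=\overline{\Phi_1(-\bx)},\qquad
\lambda_\sharp\equiv-2i\langle\Phi_2,\D_{x_1}\Phi_1\rangle\ne0 .
\]
\end{definition}

By \cite[Theorem 5.1]{FW12}, if the lowest nonconstant Fourier coefficient $V_{1,1}$ of $V$ is nonzero, then $-\Delta+\epsilon V$ has a Dirac point for all real $\epsilon$ outside a countable closed set, and for all small $\epsilon\neq0$. Set
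\begin{equation}\label{beta}
\beta_1=\int_\Omega|\Phi_1|^4\,d\bx,\qquad \beta_2=\int_\Omega|\Phi_1|^2|\Phi_2|^2\,d\bx .
\end{equation}
Then $\beta_1>0$ and, by Cauchy--Schwarz, $0\le\beta_2\le\beta_1$. For $\alpha=(\alpha_1,\alpha_2)$ write $\alpha\cdot\Phi=\alpha_1\Phi_1+\alpha_2\Phi_2$ and
\[
\cD\alpha=\begin{pmatrix}\overline{\lambda_\sharp}(\D_{X_1}+i\D_{X_2})\alpha_2\\ \lambda_\sharp(\D_{X_1}-i\D_{X_2})\alpha_1\end{pmatrix},\qquad
\cN(\alpha)=g\begin{pmatrix}(\beta_1|\alpha_1|^2+2\beta_2|\alpha_2|^2)\alpha_1\\ (2\beta_2|\alpha_1|^2+\beta_1|\alpha_2|^2)\alpha_2\end{pmatrix}.
\]

\begin{proposition}[\cite{FW12,FW}; see also {\cite[\S\S2--3]{AS}}]\label{prop:proj}
If $u=\alpha(\bX)\cdot\Phi(\bx)$, then for $l=1,2$,
\[
\langle\Phi_l,2\nabla_\bX\cdot\nabla_\bx u\rangle=i(\cD\alpha)_l,\qquad \langle\Phi_l,g|u|^2u\rangle=\cN(\alpha)_l .
\]
\end{proposition}

The ansatz $\psi\approx e^{-i\mu_\star t}\delta^{1/2}\alpha(\bX,T)\cdot\Phi(\bx)$, with $\bX=\delta\bx$ and $T=\delta t$, therefore leads to the system of \cite[\S4]{FW}:
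\begin{equation}\label{nld}
\D_T\alpha+\cD\alpha+i\cN(\alpha)=0 .
\end{equation}
This is a semilinear symmetric hyperbolic system. It is locally well-posed in $H^2$, higher regularity persists, and signals travel at speed at most $v=|\lambda_\sharp|$. It is invariant under constant phase rotations and under the scaling
\begin{equation}\label{scaling}
\alpha\mapsto L^{1/2}\alpha(L\bX,LT),\qquad L>0 .
\end{equation}

\begin{remark}\label{rem:beta}
The condition $\beta_1>2\beta_2$ will play a role below. It holds for the tight-binding system of \cite{ANZ}, in which $\beta_2=0$. It also holds at the lowest Dirac point of $-\Delta+\epsilon V$ when $V_{1,1}\ne0$ and $\epsilon\ne0$ is small. Indeed, $|\bK|^2$ is a simple eigenvalue of $-\Delta$ in the symmetry class of $\Phi_1$. So, up to a phase, $\Phi_1$ tends uniformly to $(3|\Omega|)^{-1/2}\sum_{a=0}^2\overline\tau^{\,a}e^{iR^a\bK\cdot\bx}$ as $\epsilon\to0$. In the limit
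\[
|\Omega|\,|\Phi_1|^2=1+\tfrac13\sum_{a\ne b}\tau^{b-a}e^{i(R^a\bK-R^b\bK)\cdot\bx},
\]
and Parseval's identity gives $|\Omega|\beta_1\to5/3$ and $|\Omega|\beta_2\to2/3$.
\end{remark}

\section{Blow-up for the nonlinear Dirac equation}\label{sec:blowup}

Fix $\chi\in C_c^\infty(\R^2)$ with $\chi=1$ for $|\bX|\le1$ and $\chi=0$ for $|\bX|\ge2$.

\begin{theorem}\label{thm:blowup}
Let $\lambda_\sharp\ne0$, $g\ne0$, $\beta_1>0$ and $0\le\beta_2\le\beta_1$. If $\beta_1>2\beta_2$, let $k=\infty$. Otherwise let $k\ge2$ be any integer.
\begin{enumerate}
\item There are $\omega\in\R$ and $A\in C^k(\R^2;\C^2)$, not identically zero on $|\bY|<v$, such that
\begin{equation}\label{ss}
\alpha^{\rm ss}(\bX,T)=|T|^{-\frac12+i\omega}A(\bX/|T|),\qquad T<0,
\end{equation}
solves \eqref{nld}, and
\begin{equation}\label{symbol}
|\D^aA(\bY)|\le C_a(1+|\bY|)^{-\frac12-|a|}\quad\text{for all multi-indices with }|a|\le k .
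\end{equation}
\item For all large $L$, the solution $\alpha$ of \eqref{nld} with data $\alpha(\bX,-1)=\chi(\bX/L)A(\bX)\in C_c^k$ exists for $-1\le T<0$. It equals $\alpha^{\rm ss}$ for $|\bX|\le L-v$, and
\[
C^{-1}|T|^{-1/2}\le\|\alpha(\cdot,T)\|_{L^\infty}\le C|T|^{-1/2}.
\]
\end{enumerate}
In particular, \eqref{nld} is not globally well-posed in $H^s(\R^2)$ for any $s>1$.
\end{theorem}

\begin{remark}
By \eqref{scaling}, blow-up occurs for data of arbitrarily small $L^2$ norm. When $\beta_1>2\beta_2$ the proof gives infinitely many smooth profiles, at least one for each sufficiently large angular momentum.
\end{remark}

\begin{proof}[Proof of (2), given (1)]
Let $\alpha^{\rm out}$ be the solution with data $\chi_L^{\rm out}A$ at $T=-1$, where
\[
\chi_L^{\rm out}(\bX)=\chi(\bX/L)-\chi(4\bX/L).
\]
After the rescaling \eqref{scaling} these data are bounded in $H^2$ uniformly in $L$, by \eqref{symbol}. Hence $\alpha^{\rm out}$ lives for a time at least proportional to $L$. Take $L>8v$ so large that it exists on $[-1,0]$. By finite speed of propagation, $\alpha^{\rm out}=\alpha^{\rm ss}$ on $L/2+v\le|\bX|\le L-v$. Define $\alpha=\alpha^{\rm ss}$ for $|\bX|\le L-v$ and $\alpha=\alpha^{\rm out}$ for $|\bX|\ge L/2+v$. This is the solution with the stated data, and the bounds follow from \eqref{ss}.
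\end{proof}

\noindent\emph{Remarks on the proof of (1):} For vortex solutions the profile satisfies a system of ordinary differential equations, singular at the origin and on the light cone. The system is not autonomous, but it has a first integral. On the zero level of that integral we find a quadrant with two properties: orbits can leave it only transversally, and orbits which never leave it are regular at the origin. A shooting argument then produces profiles. A typical profile has only finitely many derivatives on the light cone. To obtain smooth ones we shoot within a family of solutions which are analytic there. For large angular momentum this family is governed by a scalar equation with an explicit constant solution, which separates the two ways of leaving the quadrant.
\medskip

Earlier work on \eqref{nld} includes local well-posedness at low regularity \cite{Lee}, stationary vortices \cite{BF}, and local decay of small global solutions \cite{HMM}. For Lorentz invariant cubic nonlinearities in two dimensions, small data in the critical space give global solutions \cite{BC,BH}. In one dimension, bounded self-similar profiles are ruled out in \cite{HP}. The closest blow-up result we know is that of Dong and Zhao \cite{DZ} for the three-dimensional Soler model. It uses a cascade of interacting beams and does not give a profile. Our shooting argument is an instance of Wa\.zewski's principle \cite{Waz}. The selection of profiles by smoothness on a characteristic cone is familiar from wave equations \cite{BBMW} and from imploding fluids \cite{MRRS}.

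\section{The self-similar profile}\label{sec:profile}

\subsection{Reduction to a flow on a surface}
The map $(\alpha_1,\alpha_2)\mapsto(\overline{\alpha_2},\overline{\alpha_1})$ reverses the sign of $g$. After multiplying $\alpha_2$ by a phase and rescaling $\bX$ and $\alpha$, we may thus assume $\lambda_\sharp=1$ and $g(\beta_1+2\beta_2)=2$. One parameter remains:
\[
\gamma=\frac{\beta_1-2\beta_2}{\beta_1+2\beta_2}\in[-\tfrac13,1].
\]
Let $(r,\theta)$ be polar coordinates for $\bX$, let $m\ge0$ be an integer, and put $\kappa=m+\frac12$. With $\omega>0$ and $y=r/|T|$, we seek
\begin{equation}\label{vortex}
\alpha_1=r^{-\frac12+i\omega}\,\frac{P(y)+Q(y)}{\sqrt2}\,e^{-im\theta},\qquad
\alpha_2=r^{-\frac12+i\omega}\,\frac{P(y)-Q(y)}{\sqrt2}\,e^{-i(m+1)\theta}.
\end{equation}
Introduce the real quantities
\[
\rho=|P|^2+|Q|^2,\qquad j=|P|^2-|Q|^2,\qquad \sigma+i\nu=2\overline PQ .
\]
Using $\D_{X_1}\pm i\D_{X_2}=e^{\pm i\theta}(\D_r\pm ir^{-1}\D_\theta)$, we find that \eqref{nld} becomes
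\begin{equation}\label{PQ}
\begin{aligned}
y(1+y)P'&=-i\big[(\rho+\omega)P+(\gamma\sigma+i\kappa)Q\big],\\
y(1-y)Q'&=\phantom{-}i\big[(\rho-\omega)Q+(\gamma\sigma-i\kappa)P\big].
\end{aligned}
\end{equation}
On $0<y<1$ let $\xi=\log\big(y^2/(1-y^2)\big)$, so that $\D_\xi=\frac12y(1-y^2)\D_y$. Then \eqref{PQ} gives
\begin{equation}\label{real}
\rho_\xi=\sigma W,\qquad j_\xi=-y\sigma W,\qquad \nu_\xi=\sigma M,\qquad \sigma_\xi=G,
\end{equation}
where
\begin{gather*}
W=\kappa+\gamma\nu,\qquad M=(1+\gamma)\rho-y(\omega-\gamma j),\\
G=-\nu(\rho-\omega y)+\kappa(\rho+yj)=-\nu M+W(\rho+yj).
\end{gather*}
Two consequences of \eqref{real} are
\begin{align}
M_\xi&=\sigma W\big(1+\gamma(1-y^2)\big)-\tfrac12y(1-y^2)(\omega-\gamma j),\label{Mxi}\\
J'&=\rho,\qquad\text{where } J=j+y\rho .\label{J}
\end{align}

The right-hand sides of \eqref{PQ} are $-i\D_{\overline P}\cE$ and $i\D_{\overline Q}\cE$, with $\cE$ as in \eqref{Sigma} below. Hence $\cE$ is conserved. We work on the surface
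\begin{equation}\label{Sigma}
\Sigma:\qquad \rho=\sqrt{j^2+\sigma^2+\nu^2},\qquad \cE\equiv\omega j-\kappa\nu+\tfrac12(\rho^2+\gamma\sigma^2)=0,
\end{equation}
which is invariant under \eqref{real}. Since $\gamma\ge-\frac13$,
\begin{equation}\label{bound}
\rho\le3(\omega+\kappa)\quad\text{on }\Sigma .
\end{equation}
So solutions on $\Sigma$ exist on all of $0<y<1$. Each of them comes from a solution of \eqref{PQ}: choose $(P,Q)$ to match at one value of $y$ and use uniqueness.

\subsection{A quadrant with transversal exits}
Let $\cQ=\Sigma\cap\{\sigma>0,\ \nu<0\}$. We follow solutions in the direction of decreasing $y$.

\begin{lemma}\label{lem:exit}
Let $0<y_0<y_1<1$. Suppose a solution of \eqref{real} lies in $\cQ$ for $y_0<y\le y_1$, but not at $y_0$. Then at $y_0$ one of the following holds:
\[
{\rm(I)}\quad \sigma=0,\ \nu<0,\ \sigma'>0;\qquad\qquad {\rm(II)}\quad \nu=0,\ \sigma>0,\ \nu'<0 .
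\]
\end{lemma}

\begin{proof}
At $y_0$ we have $\rho>0$ by uniqueness. Then $j<0$, because $\cE=0$ and $\nu\le0$.

Suppose $\sigma=\nu=0$ at $y_0$. Then $j=-\rho$ and $\rho=2\omega$, so $M=\omega\big(2+2\gamma-y(1+2\gamma)\big)>0$. Thus $\nu_\xi=\sigma M>0$ just to the right of $y_0$, and $\nu>0$ there. This is a contradiction.

Suppose $\sigma=0$ and $\nu<0$. Then $G\ge0$. If $G=0$, all four derivatives in \eqref{real} vanish, and so $G'=\omega\nu+\kappa j<0$. This makes $\sigma$ negative to the right of $y_0$, again a contradiction. Hence (I) holds.

Suppose $\nu=0$ and $\sigma>0$. Then $M\le0$. Assume $M=0$, that is, $y(\omega-\gamma j)=(1+\gamma)\rho>0$. Since $\sigma^2=\rho^2-j^2$, the equation $\cE=0$ reads
\[
|j|(2\omega-\gamma j)=(1+\gamma)\rho^2=y\rho(\omega-\gamma j).
\]
Therefore $|j|<y\rho$, and $\sigma>\rho u$ with $u=\sqrt{1-y^2}$. Now \eqref{Mxi}, $\kappa\ge\frac12$ and $\gamma\le1$ give
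\[
M_\xi>\tfrac12\rho u(1+\gamma u^2)-\tfrac12(1+\gamma)\rho u^2=\tfrac12\rho u(1-u)(1-\gamma u)\ge0 .
\]
So $\nu_{\xi\xi}=\sigma M_\xi>0$, and $\nu>0$ to the right of $y_0$. This contradiction proves (II).
\end{proof}

Each type of exit is therefore stable under small changes of the data and of $\omega$. By connectedness we obtain the \emph{shooting principle}: if a continuous path of data in $\cQ$ at $y_1$, along which $\omega$ may vary, has exits of both types, then one of its solutions stays in $\cQ$ for all $0<y\le y_1$.

\begin{lemma}\label{lem:profile}
Let $(P,Q)$ be a $C^k$ solution of \eqref{PQ} on an open interval containing $(0,1]$. Suppose that on $(0,1)$ it is nonzero and satisfies $\cE=0$ and $\sigma\ge0\ge\nu$. Then it extends to all $y>0$, and \eqref{vortex} has the properties in part (1) of Theorem \ref{thm:blowup}.
\end{lemma}

\begin{proof}
\emph{The origin.} Since $-\rho\le\nu\le0$, we have $G\ge\rho\big(\kappa-(\kappa+\omega)y\big)$. For small $y$ this gives
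\[
y\sigma'\ge2(\kappa-Cy)\rho\ge2(\kappa-Cy)\sigma .
\]
It follows first that $\sigma=O(y^{2\kappa})$, and then that $\int_{y/2}^y\rho(y')\,dy'/y'=O(y^{2\kappa})$. Because $|y\rho'|\le C\rho$, we conclude that $\rho=O(y^{2\kappa})$. Thus $A=\alpha(\cdot,-1)$ is bounded near $\bY=0$. Away from $0$ it solves
\[
(\bY\cdot\nabla+\cD+\tfrac12-i\omega)A=-i\cN(A).
\]
Being bounded, it also solves this equation in distributions across $0$. The principal symbol has determinant $|\mathbf p|^2-(\bY\cdot\mathbf p)^2$ at frequency $\mathbf p$, so the operator is elliptic for $|\bY|<1$. Interior $L^p$ regularity and iteration show that $A$ is smooth near $0$.

\emph{The exterior.} In the variable $s=1/y=-T/r$, system \eqref{PQ} is
\[
(1+s)P_s=i\D_{\overline P}\cE,\qquad (1-s)Q_s=i\D_{\overline Q}\cE .
\]
This is regular for $|s|<1$. By continuity $\cE=0$ there as well, so by \eqref{bound} the solution continues smoothly through $s=0$. Hence \eqref{vortex} is $C^k$ on $\{T\le0\}\setminus\{(0,0)\}$. It is homogeneous of degree $-\frac12+i\omega$ in $(\bX,T)$, which gives \eqref{ss} and \eqref{symbol}.
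\end{proof}

It remains to produce solutions to which Lemma \ref{lem:profile} applies.

\subsection{Smooth profiles for $\beta_1>2\beta_2$}

\begin{proposition}\label{prop:smooth}
Let $0<\gamma\le1$. For every sufficiently large $m$ there are $\omega>0$ and a solution of \eqref{PQ} which is analytic near $y=1$ and lies in $\cQ$ for $0<y\le1$.
\end{proposition}

\begin{proof}
\emph{Step 1: rescaling near the light cone.} Put
\[
c=\sqrt{3+4\gamma},\qquad q=2(1+\gamma)^2,\qquad \sigma_*=c/\gamma,\qquad \ell=\kappa/(\gamma c),\qquad \eps=\ell^{-2}.
\]
Replace $\omega$, $y$, $\rho$, $j$, $\nu$ by $b$, $z$, $\rho_1$, $j_1$, $n$, where
\begin{gather*}
\omega=(2+3\gamma)\ell+\frac{(1+\gamma)b^2}{c^2\ell},\qquad y=1-\eps z,\\
(\rho,j,\nu)=\ell\,(2+2\gamma,\,-1-2\gamma,\,-c)+\ell^{-1}(\rho_1,j_1,n).
\end{gather*}
The variable $\sigma$ is not rescaled. Note that $W=\gamma n/\ell$. In this step $O(\eps)$ denotes $\eps$ times an analytic function of $\eps$ and the other variables, defined on any given bounded set when $|\eps|$ is small.

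The terms of order $\ell^2$ cancel in the two equations \eqref{Sigma}, which become
\begin{align*}
4(1+\gamma)\rho_1+2(1+2\gamma)j_1&=\sigma^2-2cn+O(\eps),\\
4(1+\gamma)\rho_1+2(2+3\gamma)j_1&=-\gamma(\sigma^2-2cn)+2(1+\gamma)(1+2\gamma)b^2/c^2+O(\eps).
\end{align*}
So $(\sigma,n)$ are coordinates on this part of $\Sigma$, with
\[
j_1=cn-\frac{\sigma^2}2+\frac{(1+2\gamma)b^2}{c^2}+O(\eps),\qquad
\rho_1=\frac{\sigma^2}2-cn-\frac{(1+2\gamma)^2b^2}{2(1+\gamma)c^2}+O(\eps).
\]
Substitution into $M$ gives
\begin{equation}\label{w}
w\equiv-\ell M=cn-\tfrac12(\sigma^2-b^2)-qz+O(\eps).
\end{equation}
Let $\Theta=z\,d/dz$, so that $\D_\xi=-\frac12y(1+y)\Theta$. On $\Sigma$, system \eqref{real} becomes
\begin{equation}\label{inner1}
\Theta\sigma=cw-\gamma n+O(\eps),\qquad \Theta n=\sigma w+O(\eps).
\end{equation}
By \eqref{w}, the coefficient of $n$ in the first equation is $c^2-\gamma>0$, so that equation can be solved for $n$. Also $\Theta w=\gamma\sigma n-qz+O(\eps)$. Hence \eqref{inner1} is equivalent to the scalar equation
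\begin{equation}\label{inner2}
\Theta^2\sigma=\frac\gamma2\,\sigma(\sigma^2-b^2)+\gamma qz\,(\sigma-\sigma_*)+\eps F(z,\sigma,\Theta\sigma,b,\eps),
\end{equation}
with $F$ analytic. For $\eps=0$ and $b=\sigma_*$ it has the constant solution $\sigma\equiv\sigma_*$.

\emph{Step 2: a curve of analytic solutions.} For a small $z_0>0$, let $\cA$ be the Banach algebra of real power series $f=\sum f_lz^l$ with $\sum|f_l|z_0^l<\infty$. Let $\cA_2=\{f\in\cA:\Theta^2f\in\cA\}$. Put $d=\sqrt\gamma\,\sigma_*$ and fix an integer $N\ge d$. We solve \eqref{inner2} for $(\sigma,b)\in\cA_2\times\R$, with the side condition that the coefficient of $z^N$ in $\sigma$ equals a given number $h$.

The linearization at $\sigma=b=\sigma_*$, $\eps=0$ is
\[
(f,b')\mapsto\big(\Theta^2f-(d^2+\gamma qz)f+d^2b',\ f_N\big),\qquad \cA_2\times\R\to\cA\times\R .
\]
It has index zero, since $\Theta^2+1:\cA_2\to\cA$ is invertible and $\cA_2\subset\cA$ is compact. Its first component vanishes exactly when
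\begin{equation}\label{rec}
f_0=b',\qquad (l^2-d^2)f_l=\gamma qf_{l-1}\quad(l\ge1).
\end{equation}
If $f_N=0$, then \eqref{rec}, read downward and upward from $N$, gives $f=0$ and $b'=0$. So the linearization is invertible, whether or not $d$ is an integer. The implicit function theorem gives solutions $\sigma(z;h,\eps)$, $b(h,\eps)$, depending analytically on small $(h,\eps)$.

\emph{Step 3: the limit $\eps=0$.} The function $f=\D_h\sigma(\cdot\,;0,0)$ satisfies \eqref{rec} with $f_N=1$ and $b'=\D_hb(0,0)$. It is entire, and $f_l>0$ for $l\ge N$. Choose $z_1>z_0$ with $f(z_1)>|f_0|$ and $\Theta f(z_1)>0$. For small $h\ne0$ the solution extends to $[0,z_1]$ and is positive there. At $z_1$ the three quantities
\[
\sigma-\sigma_*,\qquad \sigma-b,\qquad \Theta\sigma
\]
all have the sign of $h$. By \eqref{inner2} so does $\Theta^2\sigma$, and all these signs persist for $z>z_1$ as long as $\sigma>0$. Fix small $h_-<0<h_+$.

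For $h=h_-$, $\sigma$ is decreasing and concave in $\log z$ beyond $z_1$. It therefore crosses zero at a finite $z$.

For $h=h_+$, $\sigma$ is increasing and convex in $\log z$ beyond $z_1$, with $\Theta^2\sigma\ge\frac\gamma2\sigma(\sigma^2-b^2)$. So $\sigma\to\infty$ as $z$ tends to some finite $z_*$. Multiplying \eqref{inner2} by $\Theta\sigma$ and integrating gives $(\Theta\sigma)^2=\frac\gamma4\sigma^4+O(\sigma^2)$. Then \eqref{w} and \eqref{inner1} yield
\begin{equation}\label{asym}
n\sim\frac{\sigma^2}{2(c-\sqrt\gamma)},\qquad w\sim\sqrt\gamma\,n\qquad(z\uparrow z_*).
\end{equation}

\emph{Step 4: the exits for small $\eps>0$.} As $\eps\to0$, the solutions converge on compact subintervals of the existence interval of the limit. On such an interval $\nu=-\ell(c-\eps n)<0$ for small $\eps$. Hence for $h=h_-$ the exit is of type (I).

We claim that for $h=h_+$ it is of type (II). Here $n$ must grow to $c/\eps$, so we return to the exact equations. Let a dot denote $-\D_\xi$, and consider $z\le2z_*$. We have $\rho+yj=J+(1-y)(\rho-j)$ and $J(1)=\ell+O(\ell^{-1})$. By \eqref{J} and \eqref{bound}, it follows that $\rho+yj\le\ell(1+C_*\eps)$. As long as $\sigma,n\ge0$, equations \eqref{real} and \eqref{Mxi} give
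\begin{equation}\label{exact}
\dot n=\sigma w,\qquad \dot w\ge\gamma\sigma n-C_*,\qquad \dot\sigma\ge(c-\eps n)w-\gamma n(1+C_*\eps).
\end{equation}
Here $C_*$ depends on $z_*$ but not on $\eps$.

Since $c^2>4\gamma$, we can fix $a$ with $\sqrt\gamma<a<c/2$. Put $c_1=c/2-a$. By \eqref{asym} there is $z_2<z_*$ such that, for all small $\eps$, the solution is in $\cQ$ on $[0,z_2]$ and its values $\sigma_2,n_2,w_2$ at $z_2$ satisfy
\begin{equation}\label{start}
aw_2>\gamma n_2>0,\qquad \gamma\sigma_2n_2\Big(a-\frac\gamma a\Big)>aC_*,\qquad \frac{\pi a}{\gamma\sqrt{c_1n_2}}<\log2 .
\end{equation}
Continue the solution beyond $z_2$ for as long as the four conditions
\[
\sigma>0,\qquad aw>\gamma n,\qquad z<2z_*,\qquad \eps n<c
\]
hold. On this interval $n$ increases, and \eqref{exact} gives $\sigma\,d\sigma/dn\ge c-\eps n-a(1+C_*\eps)$. We integrate and use $\eps(n+n_2)/2\le c/2+\eps n_2/2$. For small $\eps$ the result is
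\[
\sigma^2\ge\sigma_2^2+c_1(n-n_2).
\]
So the first condition does not fail. At a point where $aw=\gamma n$ we would have
\[
a\dot w-\gamma\dot n\ge\gamma\sigma n(a-\gamma/a)-aC_*>0
\]
by \eqref{start}, so the second does not fail. Finally, $dz/z\le|d\xi|=dn/(\sigma w)$, and hence
\[
\log\frac z{z_2}\le\frac a\gamma\int_{n_2}^\infty\frac{dn}{n\sqrt{c_1(n-n_2)}}=\frac{\pi a}{\gamma\sqrt{c_1n_2}}<\log2 .
\]
So the third does not fail either. The solution therefore reaches $\eps n=c$, that is $\nu=0$, with $\sigma>0$. This proves the claim.

\emph{Step 5: conclusion.} If $m$ is large, then $\eps=(\gamma c/\kappa)^2$ is small. For all $h\in[h_-,h_+]$ the solution lies in $\cQ$ for $0\le z\le z_0$. By the shooting principle, for some $h$ it lies in $\cQ$ for all $0<y\le1$. Let $(P,Q)$ be a corresponding solution of \eqref{PQ} on $(0,1)$. Near $y=1$ the functions $\rho,j,\sigma,\nu$ are analytic, $\rho+j>0$, and $Q=P(\sigma+i\nu)/(\rho+j)$. The first equation of \eqref{PQ} is then a linear equation for $P$, regular at $y=1$, with analytic coefficients. So $(P,Q)$ continues analytically across $y=1$.
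\end{proof}

\subsection{Profiles of class $C^k$ for $\beta_1\le2\beta_2$}

\begin{proposition}\label{prop:Ck}
Let $-\frac13\le\gamma\le0$, $m=0$ and $k<\infty$. For a suitable $\omega>0$ there is a solution of \eqref{PQ} satisfying the hypotheses of Lemma \ref{lem:profile}.
\end{proposition}

\begin{proof}
\emph{Step 1: a solution inside the light cone.} Let $\omega>0$. Write $j=-\rho\cos\vartheta_1$ and $\sigma+i\nu=\rho\sin\vartheta_1\,e^{-i\vartheta_2}$, with $0<\vartheta_1<\frac\pi2$ and $0\le\vartheta_2\le\frac\pi2$. On $\Sigma$,
\[
\rho\,(1+\gamma\sin^2\vartheta_1\cos^2\vartheta_2)=2(\omega\cos\vartheta_1-\kappa\sin\vartheta_1\sin\vartheta_2).
\]
For $\vartheta_2=\frac\pi2$ and small $\vartheta_1$ we have $\sigma=0$, $\nu<0$ and $\rho>\omega$, so $G>0$ for $0<y\le1$. For $\vartheta_2=0$ and $\vartheta_1$ near $\frac\pi2$ we have $\nu=0$, $\sigma>0$ and $\rho$ small, so $M<0$ for $\frac12\le y\le1$. Join two such points by a path in the region $\kappa\tan\vartheta_1\sin\vartheta_2<\omega$ whose interior lies in $\cQ$. On this path $\rho+j$ has a positive lower bound.

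Use the path as data at $y_1\in(\frac12,1)$. Points near its two ends give exits of types (I) and (II). So some solution stays in $\cQ$ on $(0,y_1]$. By \eqref{J} and \eqref{bound}, it satisfies $J(y)\ge c_0-C(1-y)$, with $c_0>0$ and $C$ independent of $y_1$. Let $y_1\uparrow1$ along a sequence for which the values at $y=\frac12$ converge. We obtain a solution on $(0,1)$ with $\sigma\ge0\ge\nu$ and the same lower bound on $J$.

\emph{Step 2: its limit on the light cone.} Since $\gamma\le0$, we have $\rho_\xi=\sigma W\ge\kappa\sigma\ge0$. So $\rho$ converges as $y\uparrow1$, and $\int^\infty\sigma\,d\xi<\infty$. The first two $\xi$-derivatives of $\sigma$ are bounded, so $\sigma\to0$ and $G\to0$. By \eqref{J}, $j$ converges, and $\rho+j\ge c_0$ in the limit. By \eqref{Sigma}, $\nu$ converges. Its limit is negative, since $\sigma=\nu=0$ would force $j=-\rho$.

By \eqref{PQ}, $P'$ is bounded near $y=1$, so $P$ has a nonzero limit. Hence $Q=(\sigma+i\nu)/(2\overline P)$ has a limit too. After a phase rotation, and with $\rho$ now denoting the limiting value,
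\[
P(1)=\sqrt\rho\,\sin\phi,\qquad Q(1)=-i\sqrt\rho\,\cos\phi,\qquad 0<\phi<\tfrac\pi2 .
\]
The equations $G=0$ and $\cE=0$ give
\[
\omega-\rho=\kappa\tan\phi,\qquad \rho\,(1-4\sin^2\phi)=2\kappa\tan\phi .
\]
Thus $\phi<\pi/6$ and $\omega=\kappa\tan3\phi$. The right-hand side of the second equation in \eqref{PQ} vanishes at this point. Its derivative with respect to $(\operatorname{Re}Q,\operatorname{Im}Q)$ is
\[
-\frac\rho2\begin{pmatrix}0&3\\ 1-4(1+\gamma)\sin^2\phi&0\end{pmatrix}.
\]
The eigenvalues are $\pm p$, where $p>0$ and
\[
p^2=\tfrac34\rho^2\big(1-4(1+\gamma)\sin^2\phi\big)\ge\tfrac32\kappa\rho\tan\phi .
\]
So $p$ is a continuous function of $\omega$ which tends to infinity with $\omega$. Choose $\omega$ so that $p>k$ and $p$ is not an integer.

\emph{Step 3: crossing the light cone.} Let $x=1-y$. We use the Briot--Bouquet theorem \cite[Ch.~4]{IKSY}: if $F$ is analytic, $F(0,0)=0$, and $\D_UF(0,0)$ has no positive integer eigenvalue, then the system $xU_x=F(x,U)$ has an analytic solution with $U(0)=0$. For \eqref{PQ} the eigenvalues are $0,0,\pm p$. So there is an analytic solution $(P_a,Q_a)$ with the same value at $y=1$ as $(P,Q)$.

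Let $q_\pm$ be the components of $Q-Q_a$ in an eigenbasis, and put $S(x)=\sup_{(0,x]}\max|q_\pm|$. Gronwall's inequality gives $|P-P_a|\le CxS(x)$. Hence, with a suitable labeling,
\[
x\,\D_xq_\pm=\pm p\,q_\pm+o(1)S(x)\qquad(x\downarrow0).
\]
Integrate the equation for $q_-$ upward from $0$, and that for $q_+$ downward from $x$. This gives $S(x/2)\le(2^{-p}+o(1))S(x)$, so $S(x)=O(x^{p'})$ for every $p'<p$. Take $p'>k$.

By \eqref{PQ}, the $l$-th derivative of any solution is a fixed polynomial in its real components, with coefficients $O(x^{-l})$. So the $l$-th derivative of $(P-P_a,Q-Q_a)$ is $O(x^{p'-l})$, which tends to zero for $l\le k$. Extending $(P,Q)$ by $(P_a,Q_a)$ for $y\ge1$ gives a $C^k$ solution.
\end{proof}

Propositions \ref{prop:smooth} and \ref{prop:Ck}, with Lemma \ref{lem:profile}, complete the proof of Theorem \ref{thm:blowup}.

\section{NLS / GP and the collapse of wave packets}\label{sec:nls}

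We return to \eqref{nls}, with general $\lambda_\sharp$ and $g$. The interval $-1\le T<0$ corresponds to $-\delta^{-1}\le t<0$. At time $t$ the core of the packet has width of order $|t|$, measured in lattice units.

\begin{theorem}\label{thm:nls}
Let $V$ be a honeycomb lattice potential with a Dirac point at which $\beta_1>2\beta_2$, for example a weak potential as in Remark \ref{rem:beta}. Let $g\ne0$, and let $\alpha$ be a smooth compactly supported solution from Theorem \ref{thm:blowup}. Fix $s\ge2$ and $0<\eps_1<\frac12$.

There are constants $t_0$ and $C$, independent of $\delta$, with the following property. For every $0<\delta<1/t_0$, equation \eqref{nls} has a solution on $-\delta^{-1}\le t\le-t_0$, with initial data in $C_c^\infty$, of the form
\[
\psi^\delta(\bx,t)=e^{-i\mu_\star t}\Big(\delta^{1/2}\,\alpha(\delta\bx,\delta t)\cdot\Phi(\bx)+\eta^\delta(\bx,t)\Big),
\]
where, on this whole interval,
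\begin{equation}\label{eta}
\|\eta^\delta(\cdot,t)\|_{H^s}\le C|t|^{-\frac12+\eps_1},\qquad \|\eta^\delta(\cdot,t)\|_{L^\infty}\le C|t|^{-\frac32+\eps_1},
\end{equation}
and
\begin{equation}\label{amp}
C^{-1}|t|^{-1/2}\le\|\psi^\delta(\cdot,t)\|_{L^\infty}\le C|t|^{-1/2}.
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{amp}, the amplitude starts at order $\delta^{1/2}$ and reaches a level independent of $\delta$. For $g>0$, conservation of mass and energy shows that $\psi^\delta$ exists for all time. So a global solution of NLS/GP can have an envelope which becomes singular after time $\delta^{-1}$, in contrast with the time scale $\delta^{-2+\eps_1}$ of the linear theory \cite{FW,FW14}. The data in Theorem \ref{thm:nls} are prepared: $\eta^\delta$ need not vanish initially, but its relative size is then $O(\delta^{1-\eps_1})$ in both norms.
\end{remark}

\noindent\emph{Remarks on the proof:} The linearized flow can amplify errors by a large power of $\delta^{-1}$ during the collapse, so an expansion in powers of $\delta$ is not enough. We choose correctors which are themselves self-similar, up to logarithms. The expansion then proceeds in powers of $1/|t|$.

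\subsection{The two-scale hierarchy}
Substitute $e^{-i\mu_\star t}\sum_{n\ge0}\delta^{n+1/2}u_n(\delta\bx,\delta t,\bx)$ into \eqref{nls}, with $u_n(\bX,T,\cdot)\in L^2_\bK$. With $u_{-1}=u_{-2}=0$, we get
\begin{equation}\label{hier}
(H_V-\mu_\star)u_n=(i\D_T+2\nabla_\bX\cdot\nabla_\bx)u_{n-1}+\Delta_\bX u_{n-2}-g\!\!\sum_{a+b+c=n-1}\!\!u_au_b\overline{u_c}.
\end{equation}
Write $u_n=\alpha^{(n)}\cdot\Phi+u_n^\perp$, with $u_n^\perp$ orthogonal to $\Phi_1,\Phi_2$. Then $u_0^\perp=0$. The operator $H_V-\mu_\star$ is invertible on the orthogonal complement of its null space, and the inverse preserves smoothness. So \eqref{hier} determines $u_n^\perp$. By Proposition \ref{prop:proj}, the solvability conditions are \eqref{nld} for $\alpha^{(0)}$, and
\begin{equation}\label{lin}
\D_T\alpha^{(n)}+\cD\alpha^{(n)}+i\cN'(\alpha^{(0)})\alpha^{(n)}=F_n,\qquad n\ge1 .
\end{equation}
Here $\cN'$ is the real-linear derivative of $\cN$.

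Give $\D_\bX^a\alpha^{(l)}$ and its conjugate the weight $l+|a|+\frac12$. An \emph{expression of weight $p$} is a finite sum of monomials in the components of these quantities, each of total weight $p$ and with one more unconjugated than conjugated factor. Its coefficients are either constants or smooth functions in $L^2_\bK$. By \eqref{nld} and \eqref{lin}, $\D_T$ raises the weight by one. Induction in \eqref{hier} shows that $u_n^\perp$ and $F_n$ are expressions in $\alpha^{(0)},\dots,\alpha^{(n-1)}$, of weights $n+\frac12$ and $n+\frac32$ respectively. The coefficients of $F_n$ are constants.

\subsection{Self-similar correctors}
Let $H^\infty=\bigcap_mH^m(\R^2)$.

\begin{lemma}\label{lem:corr}
With $\alpha^{(0)}=\alpha^{\rm ss}$, equations \eqref{lin} have solutions given by finite sums
\begin{equation}\label{corr}
\alpha^{(n)}=|T|^{-\frac12-n+i\omega}\sum_l(\log|T|)^lA_{n,l}(\bX/|T|),\qquad A_{n,l}\in H^\infty,\quad n\ge1 .
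\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on $n$. Let $\bY=\bX/|T|$. A monomial of weight $p\ge\frac32$ in the terms already constructed equals $|T|^{-p+i\omega}$ times a polynomial in $\log|T|$ with coefficients in $H^\infty(\R^2_\bY)$. This is clear if the monomial contains a corrector. If it does not, it follows from \eqref{symbol}, since $(1+|\bY|)^{-3/2}\in L^2$.

Put $\varsigma=-\log|T|$ and $\alpha^{(n)}=|T|^{-1/2+i\omega}U(\bY,\varsigma)$. Then \eqref{lin} becomes
\begin{equation}\label{U}
(\D_\varsigma+\cL_0+B)U=e^{n\varsigma}\sum_l\varsigma^lf_l,\qquad f_l\in H^\infty,
\end{equation}
where $\cL_0=\bY\cdot\nabla+\cD+\frac12-i\omega$ and $B=i\cN'(A)$. We regard \eqref{U} as a real system with four components and complexify it. Then $B$ is a smooth matrix function which tends to zero at infinity with all its derivatives.

The linear Dirac flow preserves $\|\nabla^m\cdot\|_{L^2}$ for each $m\ge0$. By the change of variables, $e^{-\varsigma\cL_0}$ multiplies this norm by $e^{(1/2-m)\varsigma}$. Thus
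\[
\cG_0(\zeta)=\int_0^\infty e^{-\zeta\varsigma}e^{-\varsigma\cL_0}\,d\varsigma=(\zeta+\cL_0)^{-1}
\]
is a holomorphic family of operators on $H^m$ for $\operatorname{Re}\zeta>\frac12$. For $m\ge1$ it satisfies
\begin{equation}\label{gain}
\|\nabla^m\cG_0(\zeta)f\|_{L^2}\le m^{-1}\|\nabla^mf\|_{L^2}.
\end{equation}

Take $m\ge2(\|B\|_{L^\infty}+1)$, and use the norm $\|f\|_{L^2}+\|\nabla^mf\|_{L^2}$ on $H^m$. Let $\Pi$ be the Fourier projection onto a ball. If the ball is large enough, Leibniz' rule gives
\[
\|B(1-\Pi)f\|_{H^m}\le(\|B\|_{L^\infty}+1)\|\nabla^mf\|_{L^2}.
\]
By \eqref{gain}, $B(1-\Pi)\cG_0(\zeta)$ has norm at most $\frac12$. The operator $B\Pi\cG_0(\zeta)$ is compact. For large real $\zeta$ we also have $\|B\cG_0(\zeta)\|<1$. The analytic Fredholm theorem now shows that
\[
\cG(\zeta)=\cG_0(\zeta)\big(I+B\cG_0(\zeta)\big)^{-1}
\]
is meromorphic in $\operatorname{Re}\zeta>\frac12$ as a family of operators on $H^m$. It satisfies $(\zeta+\cL_0+B)\cG(\zeta)f=f$.

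For $f\in H^\infty$, the function $\cG(\zeta)f$ is the same for any two admissible $m$. This holds for large real $\zeta$ by the Neumann series, and then everywhere by continuation. So its Laurent coefficients lie in $H^\infty$. Define
\[
U=\operatorname*{Res}_{\zeta=n}\ e^{\zeta\varsigma}\,\cG(\zeta)\sum_l\frac{l!\,f_l}{(\zeta-n)^{l+1}} .
\]
This solves \eqref{U}, and it is $e^{n\varsigma}$ times a polynomial in $\varsigma$ with coefficients in $H^\infty$. Its real part gives \eqref{corr}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nls}}
We may assume that $s$ is an even integer.

\emph{Step 1: localized correctors.} By the weight structure, the hierarchy is invariant under
\[
\alpha^{(n)}\mapsto\delta^{i\omega-\frac12-n}\alpha^{(n)}(\bX/\delta,T/\delta).
\]
This map fixes $\alpha^{\rm ss}$ and replaces $\log|T|$ by $\log|T/\delta|=\log|t|$ in \eqref{corr}. Call the result the inner solution of the hierarchy.

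Define an outer solution by taking $\alpha^{(0)}=\alpha^{\rm out}$, as in section \ref{sec:blowup}, and solving the linear equations \eqref{lin} with data at $T=-1$ equal to $\chi_L^{\rm out}$ times the inner data. Each outer term is a polynomial in $\log\delta$ whose coefficients are smooth on $\R^2\times[-1,0]$, compactly supported and independent of $\delta$. The sources $F_n$ are local. By induction and finite speed of propagation, the inner and outer solutions agree for
\[
L/2+v(T+1)\le|\bX|\le L-v(T+1).
\]
We glue them. This gives a smooth solution of \eqref{hier}, compactly supported in $\bX$, with $\alpha^{(0)}=\alpha$.

Let $E$ be an expression of weight $p\ge\frac32$ in this solution, evaluated at $(\delta\bx,\delta t,\bx)$. For $1\le|t|\le\delta^{-1}$ we claim that
\begin{equation}\label{weight}
\|\delta^pE\|_{W^{s,\infty}}\le C|t|^{-p+\eps_1},\qquad \|\delta^pE\|_{H^s}\le C|t|^{1-p+\eps_1}.
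\end{equation}
In the inner region, $\delta^pE$ is a sum of terms $|t|^{-p}(\log|t|)^lf(\bx/|t|)$ with $f\in H^\infty$, multiplied by functions with bounded $\bx$-derivatives of every order. This gives \eqref{weight} there. In the outer region the two norms are $O(\delta^{p-\eps_1})$ and $O(\delta^{p-1-\eps_1})$. That suffices, because $\delta\le|t|^{-1}$ and $p-1-\eps_1>0$. In the same way, \eqref{symbol} gives $\|\delta^{1/2}u_0\|_{W^{s,\infty}}\le C_1|t|^{-1/2}$.

\emph{Step 2: the approximate solution.} Let $\psi_N=\sum_{n=0}^N\delta^{n+1/2}u_n(\delta\bx,\delta t,\bx)$. By \eqref{hier}, the residual
\[
{\rm res}_N=i\D_t\psi_N-(H_V-\mu_\star)\psi_N-g|\psi_N|^2\psi_N
\]
is a finite sum of terms $\delta^pE$, with $E$ of weight $p\ge N+\frac32$. By \eqref{weight}, there are $t_N$ and $C_N$, independent of $\delta$, such that for $t_N\le|t|\le\delta^{-1}$,
\begin{equation}\label{approx}
\|\psi_N\|_{W^{s,\infty}}\le2C_1|t|^{-1/2},\qquad \|{\rm res}_N\|_{H^s}\le C_N|t|^{-N}.
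\end{equation}
The constant $C_1$ does not depend on $N$.

\emph{Step 3: the remainder.} Let $\psi^\delta=e^{-i\mu_\star t}(\psi_N+r)$ be the local $H^s$ solution of \eqref{nls} with $r=0$ at $t=-\delta^{-1}$. For a large constant $C_V$, the norm $\|r\|_*=\|(H_V+C_V)^{s/2}r\|_{L^2}$ is equivalent to the $H^s$ norm, and it is preserved by the linear flow. Since $H^s$ is an algebra,
\[
\big\||\psi_N+r|^2(\psi_N+r)-|\psi_N|^2\psi_N\big\|_*\le C\big(\|\psi_N\|_{W^{s,\infty}}+\|r\|_*\big)^2\|r\|_* .
\]
As long as $\|r\|_*\le|t|^{-1/2}$ and $|t|\ge t_N$, Duhamel's formula and \eqref{approx} give
\[
\|r(t)\|_*\le\int_{-1/\delta}^t\Big(C_0|t'|^{-1}\|r(t')\|_*+C_N'|t'|^{-N}\Big)\,dt',
\]
with $C_0$ independent of $N$ and $\delta$. Now fix $N\ge C_0+3$. By Gronwall's inequality,
\[
\|r(t)\|_*\le C_N'\int_{-\infty}^t\Big(\frac{|t'|}{|t|}\Big)^{C_0}|t'|^{-N}\,dt'\le C_N'|t|^{1-N}\le C_N'|t|^{-2}.
\]
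Choose $t_0\ge t_N$ so that the last quantity is at most $\frac12|t|^{-1/2}$ for $|t|\ge t_0$. By continuity, the solution exists and obeys this bound up to $t=-t_0$. Since $\eta^\delta=\sum_{n=1}^N\delta^{n+1/2}u_n+r$, the estimates \eqref{eta} follow from \eqref{weight}. So does the upper bound in \eqref{amp}.

For the lower bound, pick $|\bY_0|<v$ with $A(\bY_0)\ne0$. On a period cell containing $|t|\bY_0$,
\[
|\psi^\delta(\bx,t)|=|t|^{-1/2}\,|A(\bY_0)\cdot\Phi(\bx)|+O(|t|^{-\frac32+\eps_1}).
\]
The function $|A(\bY_0)\cdot\Phi|$ is periodic and not identically zero. Increasing $t_0$ if necessary, we obtain \eqref{amp}. \qed
\medskip

The hierarchy \eqref{hier} is the one used by Arbunich and Sparber \cite{AS}, who expand to second order. Their result applies to general envelopes, on intervals where the envelope is regular and the amplitude remains $O(\delta^{1/2})$. Theorem \ref{thm:nls} concerns the envelopes of Theorem \ref{thm:blowup} and reaches $|T|=t_0\delta$. The device of Step 3, in which a very accurate approximation absorbs a polynomial loss in the energy estimate, is borrowed from blow-up constructions such as \cite{BW}.
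\medskip

Some questions remain. When $\beta_1\le2\beta_2$ we obtain blow-up in $C^k$ for each finite $k$, but we have proved neither blow-up from $C^\infty$ data nor Theorem \ref{thm:nls}. Do they hold in that range? Is any of the profiles stable? And what does $\psi^\delta$ do after its core has reached the lattice scale?

\end{document}
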